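\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\newtheorem*{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\dP}{\check{\mathbb{P}}^3}
\newcommand{\CC}{\mathbf{C}}
\newcommand{\QQ}{\mathbf{Q}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\tX}{\widetilde{X}}
\newcommand{\tA}{\widetilde{A}}
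\newcommand{\tm}{\widetilde{m}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Sing}{\operatorname{Sing}}
\newcommand{\adj}{\operatorname{adj}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\Hess}{\operatorname{Hess}}
\newcommand{\HH}{\operatorname{H}}
\renewcommand{\geq}{\geqslant}
\renewcommand{\leq}{\leqslant}

\title{Cubic surfaces and self-maps of Calabi--Yau threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For a smooth cubic surface $S\subset\PP^3$, we study the variety $X$ of plane sections of $S$ equipped with a symmetric
determinantal equation. We first show that $X$ is a Calabi--Yau threefold of Picard number one with quotient
singularities. Residuation in four-nodal cubic surfaces then gives a rational self-map of $X$ of degree $64$ whose other
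dynamical degrees are at most $28$, so that the Calabi--Yau volume is its measure of maximal entropy. Lastly we prove
that the Yukawa cubic of a crepant resolution of $X$ is $S$ itself. It follows that a very general $X$ is a non-uniruled
variety with a self-map of large topological degree which is dominated neither by an abelian variety nor by any product
of curves and surfaces.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{sec:introduction}

Let $Z$ be a complex projective variety of dimension $n$ and $\Phi:Z\dashrightarrow Z$ a dominant rational map, with
dynamical degrees $\lambda_0,\ldots,\lambda_n$. One says that $\Phi$ has \textit{large topological degree} if
$\lambda_n=\deg\Phi$ exceeds all the others. The ergodic theory of these maps is well understood \cite{guedj,ds,dnt},
but much less is known about the varieties which carry them.

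For morphisms there is a structure theorem. By Nakayama--Zhang \cite{nz} and Meng \cite{meng}, a non-uniruled projective
manifold with an endomorphism of large topological degree is a finite quotient of an abelian variety. Tori are also
behind the known rigidity theorems in which the measure of maximal entropy is assumed absolutely continuous, both for
endomorphisms of projective space \cite{zdunik,bd} and for automorphisms of surfaces \cite{cd,ft}. For rational maps one
can only hope to classify the variety and not the map, since a high iterate of a map of large topological degree can be
composed with any other dominant self-map. As far as we know, every non-uniruled example so far, the first being a Kummer
surface, is dominated by an abelian variety. This leaves the following birational form of the structure theorem.

\begin{question}
Is every non-uniruled projective variety with a rational self-map of large topological degree dominated by an abelian
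variety?
\end{question}

In this paper we show that the answer is no. Let $S=\{f=0\}\subset\PP^3$ be a smooth cubic surface, and let $X$ be the
variety of pairs $(\Pi,A)$, where $\Pi$ is a plane and $A$ is a symmetric $3\times3$ matrix of linear forms on $\Pi$,
taken up to congruence, with
\[\det A=f|_\Pi.\]
Forgetting $A$ gives a triple cover $\pi:X\to\dP$ of the dual space. We describe $X$ in Section \ref{sec:threefold}.

\begin{thmA}
For every smooth cubic surface $S$, the variety $X$ is a sextic hypersurface in $\PP(1,1,1,1,2)$ with quotient
singularities, trivial canonical bundle and Picard number one. It is singular along $27$ rational curves, and the blowup
$\tX$ of its reduced singular locus is a smooth simply connected Calabi--Yau threefold with
\[h^{1,1}(\tX)=28,\qquad h^{2,1}(\tX)=4.\]
\end{thmA}

A general point $(\Pi,A)$ determines a four-nodal cubic surface $\{\det\tA=0\}$, with $\tA$ extending $A$, which touches
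$S$ along $S\cap\Pi$. The two surfaces meet residually in a second plane section $S\cap\Pi'$, and we obtain a map
\begin{align*}
\Phi:X&\dashrightarrow X\\
(\Pi,A)&\mapsto(\Pi',\tA|_{\Pi'}).
\end{align*}
The idea of producing self-maps of varieties with trivial canonical bundle by residuation is due to Voisin \cite{voisin},
who applied it to linear spaces in smooth cubics. Her examples have dimension $4,11,24,\ldots$ and were studied further
in \cite{ac,amerik,abr,bai}. Our map is a quotient of the same construction on a singular cubic eightfold, see Remark
\ref{rem:voisin}. In Section \ref{sec:map} we prove the following, where $\omega$ is a holomorphic volume form on $\tX$.

\begin{thmB}
For every smooth cubic surface $S$, the map $\Phi$ is dominant and
\[\Phi^*\omega=-8\omega,\qquad \lambda_1(\Phi)\leq10,\qquad\lambda_2(\Phi)\leq28,\qquad\lambda_3(\Phi)=64.\]
In particular $\Phi$ has large topological degree. The normalised volume $|\omega|^2$ is mixing and is the unique measure
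of maximal entropy.
\end{thmB}

Multiplication by $-2$ on an abelian threefold has the same degree and the same effect on the volume form. To see that
$X$ nevertheless does not come from an abelian variety, we study its periods in Section \ref{sec:periods}.

\begin{thmC}
For every smooth cubic surface $S$, all small deformations of $\tX$ come from deformations of $S$, and the Yukawa cubic
in $\PP\HH^1(\tX,T_{\tX})\cong\PP^3$ is projectively equivalent to $S$. If $S$ is very general, then
\begin{enumerate}
\item the Hodge structure $\HH^3(\tX,\QQ)$ is not in the tensor category generated by the cohomology of curves and
surfaces,
\item $X$ is not dominated by a product of curves and surfaces, and in particular not by an abelian variety.
\end{enumerate}
\end{thmC}

Taking products answers the Question negatively in every dimension $n\geq3$ (Corollary \ref{cor:alldim}). We do not treat
surfaces. Note also that it is the singular model $X$ which has Picard number one. Thus we do not decide whether a
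\textit{smooth} Calabi--Yau threefold of Picard number one can have a self-map of degree greater than one; for the
corresponding problem on K3 surfaces see \cite{ac,report}.

\section{Background and Notation}\label{sec:background}

We collect here the results from dynamics that we use, and some linear algebra of symmetric matrices. We work over $\CC$.

Let $\Phi$ be a dominant rational self-map of a normal projective $n$-fold $Z$ with an ample divisor $H$. If $p_k,q_k$
are the two projections from a resolution of the graph of $\Phi^k$, then
\[\lambda_j(\Phi)=\lim_{k\to\infty}\left((q_k^*H)^j\cdot(p_k^*H)^{n-j}\right)^{1/k}.\]
These limits exist, do not depend on $H$ or on the birational model, and form a log-concave sequence \cite{ds,dang}.

\begin{theorem}[\cite{guedj,ds,dnt}]\label{thm:guedj}
Suppose $Z$ is smooth and $\lambda_n>\lambda_{n-1}$. There is a probability measure $\mu$ such that
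$\lambda_n^{-k}(\Phi^k)^*\nu\to\mu$ for every smooth probability measure $\nu$. It is mixing, it is the unique measure of
maximal entropy $\log\lambda_n$, and its Lyapunov exponents are at least $\frac12\log(\lambda_n/\lambda_{n-1})$. The
repelling periodic points equidistribute to $\mu$.
\end{theorem}

Write $P_k$ for the forms of degree $k$ in $x,y,z$ and $J$ for the space of symmetric $3\times3$ matrices. A \textit{net}
is an element $A=(a_{jk})$ of $J\otimes P_1$. The group
\[G=\GL_3\times\SL_3\]
acts on nets, the first factor on the variables and the second by congruence $A\mapsto hAh^{\mathrm T}$. We have
\begin{equation}\label{eq:expand}
\det(A+tB)=\det A+t\tr(\adj(A)B)+t^2\tr(A\adj(B))+t^3\det B,
\end{equation}
and we denote by
\[\rho_A:J\to P_2,\qquad B\mapsto\tr(\adj(A)B)\]
the linear term. Its image $I_A$ is the span of the $2\times2$ minors of $A$, so the base points of $I_A$ are the points
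of $\PP^2$ where $A$ has rank at most one.

\begin{definition}
A net is \textit{decomposable} if it is congruent to one with $a_{12}=a_{13}=0$.
\end{definition}

If $A$ is decomposable then $I_A$ has a base point. Recall also that a pencil of symmetric matrices whose determinant has
distinct roots can be diagonalised by a congruence.

\begin{lemma}\label{lem:nets}
Let $A$ be a net such that $g=\det A$ defines a reduced cubic curve.
\begin{enumerate}
\item The base points of $I_A$ are singular points of $g=0$. If there are none, then $\rho_A$ is an isomorphism.
\item We have $\dim I_A\geq3$.
\item If $\ker\rho_A$ contains a non-zero singular matrix, then $A$ is decomposable.
\end{enumerate}
\end{lemma}
\begin{proof}
The partial derivatives of $g$ lie in $I_A$, which gives the first part of (1). The cone of matrices of rank at most one
is Cohen--Macaulay with Hilbert series $(1+3s)/(1-s)^3$. If $I_A$ has no base point, then $\CC[x,y,z]/(I_A)$ is the
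quotient of its coordinate ring by a linear system of parameters, and so vanishes in degree two.

For (2) we may assume that the partial derivatives of $g$ are dependent, so that $g$ is a form in $x,y$ with distinct
roots. If $\dim I_A\leq2$ then $I_A=\langle g_x,g_y\rangle$, and $A=\adj(\adj A)/g$ involves only $x$ and $y$. It is
therefore congruent to $\diag(\ell_1,\ell_2,\ell_3)$ with pairwise independent $\ell_j$. But then the three minors
$\ell_j\ell_k$ are independent.

For (3), after a congruence the singular matrix is $E_{33}$ or $E_{12}+E_{21}$. In the first case
$a_{11}a_{22}=a_{12}^2$, so the upper left block is a linear form times a constant matrix of rank at most one. A further
congruence gives $a_{12}=a_{22}=0$ and $g=-a_{11}a_{23}^2$, which is not reduced. In the second case
$a_{12}a_{33}=a_{13}a_{23}$. If $a_{33}=0$, then by symmetry we may assume $a_{13}=0$, and again $g=-a_{11}a_{23}^2$.
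Hence $a_{33}\neq0$, and by symmetry we may assume $a_{13}=ca_{33}$ and $a_{12}=ca_{23}$ for a constant $c$. Subtracting
$c$ times the third row and column from the first decomposes $A$.
\end{proof}

The first part of the following goes back to Hesse.

\begin{theorem}[{\cite[\S4]{beauville}, \cite{art}}]\label{thm:hesse}
Let $g=0$ be a smooth plane cubic. Taking a twist of the cokernel identifies the $\SL_3$-orbits of nets with determinant
$g$ with the three points of order two of its Jacobian. The Jacobian has the equation $v^2=w^3+a(g)w+b(g)$, where $a,b$
are fixed non-zero multiples of the Aronhold invariants of degrees $4$ and $6$. Both statements hold in families.
\end{theorem}

The invariants $a$ and $b$ vanish together exactly on the cubics with a singularity worse than a node.

Finally, let $V$ be a four-dimensional vector space with a fixed volume form. Denote by
\[U\subset U^+\subset\Sym^3V^\vee\]
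the open sets of cubic forms $f$ for which $S=\{f=0\}$ is smooth, respectively has at most one singular point, which is
an ordinary node. The complement of $U$ is cut out by the discriminant $\Delta$, of degree $32$, and that of $U^+$ has
codimension at least two. Given a plane $\Pi=\{t=0\}$, we complete $t$ to coordinates $x,y,z,t$ and write
\begin{equation}\label{eq:f}
f=g+tq+t^2l+t^3c,\qquad g\in P_3,\ q\in P_2,\ l\in P_1,\ c\in\CC.
\end{equation}
For $f\in U^+$ the cubic $g$ is reduced. Indeed, if $x^2$ divided $g$, the singular scheme of $S$ would contain the
scheme $x=t=q=0$, of length at least two. For $f\in U$, the quadric $q$ does not vanish at any singular point of $g=0$.

\section{The Threefold of Determinantal Plane Sections}\label{sec:threefold}

In this section we construct $X$ in families and prove Theorem A. Let
\[\cR=\{(f,i,A): f\in U^+,\ i:\CC^3\hookrightarrow V\text{ linear},\ A\text{ a net},\ f\circ i=\det A\}.\]
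This is an open subset of an affine bundle over the space of pairs $(i,A)$, so it is smooth. The quotient $\cR/\GL_3$ is
affine over $U^+\times\dP$, and taking $\SL_3$-invariants we obtain
\[\pi:\cX=\cR/\!\!/G\to U^+\times\dP.\]
We write $R$ and $X$ for the fibres of $\cR$ and $\cX$ over $f$, and $H=\pi^*\OO(1)$. Let $K\cong(\ZZ/2)^2$ be the group
of diagonal matrices in $\SL_3$ with entries $\pm1$.

\begin{lemma}\label{lem:charts}
Analytically locally over $U^+\times\dP$, we have $\cR=G\times^K\cY$ and $\cX=\cY/K$, where $\cY$ is finite over the base
and parametrises nets of the form
\begin{equation}\label{eq:chart}
A=\begin{pmatrix}\ell_1&\alpha_{12}z&\alpha_{13}z\\ \alpha_{12}z&\ell_2&\alpha_{23}z\\
\alpha_{13}z&\alpha_{23}z&\ell_3\end{pmatrix}.
\end{equation}
Here the linear forms $\ell_j$ depend only on the point of the base and the $\alpha_{jk}$ are scalars. In particular
$\pi$ is finite and the points of $\cX$ are the $G$-orbits.
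\end{lemma}
\begin{proof}
Choose locally a frame $i$ of the varying plane, so that the line $z=0$ meets the reduced cubic $g=f\circ i$ in three
distinct points. Using the tangent lines at these points we can write
\[g=\ell_1\ell_2\ell_3+z^2n\]
with linear forms $\ell_j,n$ varying holomorphically. Suppose $\det A=g$. The pencil $A|_{z=0}$ is congruent to
$\diag(\ell_1,\ell_2,\ell_3)|_{z=0}$ by a matrix of determinant $\pm1$. Changing its sign if necessary, this matrix lies
in $\SL_3$. It is then unique up to $K$, and can locally be chosen holomorphically in $A$. Comparing determinants modulo
$z^2$ shows that the transformed net has diagonal entries exactly $\ell_j$, so is of the form \eqref{eq:chart}. The
remaining condition, which defines $\cY$, is
\[2\alpha_{12}\alpha_{13}\alpha_{23}\,z-\alpha_{23}^2\ell_1-\alpha_{13}^2\ell_2-\alpha_{12}^2\ell_3=n.\]
The coefficients of $x,y,z$ give equations of degrees $2,2,3$ in $\alpha$. Their leading forms have no common zero other
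than $\alpha=0$, because the $\ell_j|_{z=0}$ are pairwise independent. Hence $\cY$ is finite over the base.
\end{proof}

\begin{lemma}\label{lem:smooth}
The morphism $\cR\to U^+$ is smooth over $U$. Hence for $f\in U$ the fibres $Y$ of the charts $\cY$ are smooth
threefolds.
\end{lemma}
\begin{proof}
We must show that $\Xi(i,A)=f\circ i-\det A$ is a submersion to $P_3$ along $R$. In the notation of \eqref{eq:f}, the
image of its differential contains $(I_A+\CC q)\cdot P_1$. If $I_A$ has no base point we are done by Lemma
\ref{lem:nets}(1). Otherwise $q$ is non-zero at every base point, so $I_A+\CC q$ is base point free, and of dimension at
least four by Lemma \ref{lem:nets}(2). Three general members form a regular sequence, whose quotient is Gorenstein with
Hilbert function $1,3,3,1$. A fourth member is non-zero in this quotient, so its multiples span the socle. This proves
surjectivity, and $\dim Y=(12+18-10)-17=3$.
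\end{proof}

Next we construct the volume form. The Poincar\'e residue
\[\Omega_f=\frac{d^{12}i\wedge d^{18}A}{d^{10}\Xi}\]
is a nowhere vanishing top form on $R$. It is $G$-invariant, since $\GL_3$ acts on its three factors through $\det^4$,
$\det^6$ and $\det^{10}$. Contracting it with a fixed basis of the Lie algebra of $G$ gives an invariant horizontal
$3$-form, that is, a compatible system $\omega=\omega_f$ of $K$-invariant volume forms on the charts $Y$. In the same
way, $\omega\wedge d^{20}f$ extends to a holomorphic volume form on the smooth charts $\cY$ over all of $U^+$. An element
$h\in\GL(V)$ induces an isomorphism $i\mapsto h\circ i$ from the fibre over $f\circ h$ to that over $f$, and
\begin{equation}\label{eq:weight}
\omega_{f\circ h}=(\det h)^{-3}\,h^*\omega_f.
\end{equation}
Thus $\omega_f$ is $\SL(V)$-invariant and homogeneous of degree $-4$ in $f$.

\begin{proposition}\label{prop:sing}
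Let $f\in U$. The singular locus of $X$ consists of one curve $C_L$ for each line $L\subset S$, which maps isomorphically
to the pencil of planes through $L$. Over each of the $45$ tritangent planes three of these curves meet, at a singularity
$\CC^3/K$. All other singularities are of type $(\CC^2/\pm1)\times\CC$. The blowup $\tX$ of the reduced singular locus is
a crepant resolution, with one exceptional divisor $E_L$ for each $L$, and these form a smooth projective family over
$U$.
\end{proposition}
\begin{proof}
The net \eqref{eq:chart} has non-trivial stabiliser exactly when two of the $\alpha_{jk}$ vanish, and is fixed by $K$
exactly when all three do. Conversely a decomposable net has non-trivial stabiliser. So $K$ acts freely away from the
decomposable nets, and in particular on a dense open subset of $Y$. As the stabilisers preserve $\omega$, they act on the
tangent space as $\diag(-1,-1,1)$ or as $K$.

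Suppose $\Pi\supset L$. The residual conic is reduced, so by Witt's theorem it is the determinant of a symmetric
$2\times2$ matrix which is unique up to congruence. Thus $\Pi$ carries exactly one orbit of decomposable nets in which
$a_{11}$ is an equation of $L$. It is diagonal if and only if $\Pi$ is tritangent. This describes $\Sing X$.

The two singularities are $w^2=u_1u_2$ and $w^2=u_1u_2u_3$. Blowing up $(w,u_1,u_2)$, respectively
$(w,u_1u_2,u_1u_3,u_2u_3)$, gives the standard toric crepant resolutions. The exceptional fibre over the origin is a
line in the first case and three lines through a point in the second. By Lemma \ref{lem:smooth} the stabilisers can be
linearised relative to $U$, so the resolutions form a smooth family.
\end{proof}

\begin{proposition}\label{prop:sextic}
For $f\in U$ we have
\[X\cong\{w^3+aw+b=0\}\subset\PP(1,1,1,1,2),\]
where $a$ and $b$ are the forms of degrees $4$ and $6$ on $\dP$ given by the invariants of the plane sections of $S$. The
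branch locus of $\pi$ is the dual surface $S^\vee$. Moreover $X$ is $\QQ$-factorial of Picard number one, and $\tX$ is
simply connected with $h^{2,0}=0$.
\end{proposition}
\begin{proof}
Call the hypersurface $X'$. Its discriminant $4a^3+27b^2$ has degree $12$ and vanishes exactly on $S^\vee$, which also
has degree $12$. The discriminant is therefore reduced, so $X'$ is regular in codimension one, hence normal and
irreducible. By Theorem \ref{thm:hesse}, $X$ and $X'$ are isomorphic over $\dP\setminus S^\vee$. Both are normal, purely
three-dimensional and finite over $\dP$, so $X\cong X'$.

It follows that $\pi_*\OO_X=\OO\oplus\OO(-2)\oplus\OO(-4)$. Quotient singularities are rational, so $h^{2,0}(\tX)=0$, and
they are $\QQ$-factorial. Next, $X$ is the quotient of the hypersurface $v^6+av^2+b=0$ in $\PP^4$ by $v\mapsto-v$. By the
Lefschetz theorem, which holds for singular hypersurfaces, the latter is simply connected with $b_2=1$. Since the
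involution has fixed points, the same is true of $X$. Finally, resolving quotient singularities does not change the
fundamental group \cite[Theorem 7.8]{kollar}.
\end{proof}

\begin{proposition}\label{prop:hodge}
We have $h^{1,1}(\tX)=28$ and $h^{2,1}(\tX)=4$.
\end{proposition}
\begin{proof}
The first number is $1+27$ by the two previous propositions. For the second we compute the Euler characteristic $e(\tX)$,
and may assume that $S$ has no Eckardt point. For $j=1,2,3$ let $e_j$ be the Euler characteristic of the locus of plane
sections with exactly $j$ nodes. Let $e_c$ and $e_t$ be those of the loci of sections with a cusp and with a tacnode.
Each line lies in five tritangent planes, and in two further planes whose residual conic is tangent to it. So
\[e_3=45,\qquad e_t=54,\qquad e_2=27(2-5-2)=-135.\]
Every point of $S$ is singular on exactly one plane section, and the universal plane section is a $\PP^2$-bundle over
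$S$. These two facts give
\begin{align*}
9&=e_1+2e_2+3e_3+e_c+e_t,\\
27&=e_1+2e_2+3e_3+2e_c+3e_t,
\end{align*}
whence $e_c=-90$ and $e_1=180$. The polynomial $w^3+aw+b$ has two distinct roots over a nodal section, and one over a
section with a cusp or tacnode. Therefore
\[e(X)=3\cdot4-(e_1+e_2+e_3)-2(e_c+e_t)=-6.\]
By Proposition \ref{prop:sing}, $e(\tX)=-6+27(2-5)+45\cdot3=48$, and this equals $2(h^{1,1}-h^{2,1})$.
\end{proof}

This completes the proof of Theorem A.

\section{Tangent Cayley Cubics and the Map $\Phi$}\label{sec:map}

Throughout this section $f\in U$. An $\SL_3$-invariant function on $R$ on which $\GL_3$ acts through $\det^k$ is the same
as a section of $kH$, and we say that it has \textit{weight} $k$. For example, the equation
\[t=\det(i(e_1),i(e_2),i(e_3),\,\cdot\,)\in V^\vee\]
of the plane $\Pi$ has weight $1$, and $\delta=\det\rho_A$, computed in fixed bases of $J$ and $P_2$, has weight $4$. Let
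\[X^\circ=\{\delta\neq0\}\subset X.\]
By Lemma \ref{lem:nets} this is the locus where $I_A$ has no base point, and it contains all points lying over smooth
sections. On $X^\circ$ the stabilisers are trivial and $A\mapsto\det A$ is a submersion, so $\pi$ is \'etale there.

\begin{lemma}\label{lem:tangent}
Let $(\Pi,A)\in X^\circ$. There is a unique symmetric matrix $\tA$ of linear forms on $V$ which restricts to $A$ on $\Pi$
and satisfies
\begin{equation}\label{eq:residual}
f=\det\tA+t^2m
\end{equation}
for some $m\in V^\vee$. Moreover $m\neq0$.
\end{lemma}
\begin{proof}
Write $\tA=A+tB$ with $B\in J$. By \eqref{eq:expand} and \eqref{eq:f} the condition is $\rho_A(B)=q$, which has a unique
solution, and then
\begin{equation}\label{eq:m}
m=l+ct-\tr(A\adj(B))-t\det B.
\end{equation}
The matrices of rank at most one have codimension three in $J$. So $\tA$ has rank at most one at some point of $\PP^3$,
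and $\det\tA$ is singular there. As $S$ is smooth, $m\neq0$.
\end{proof}

\begin{definition}
The morphism $\Phi:X^\circ\to X$ sends $(\Pi,A)$ to $(\Pi',\tA|_{\Pi'})$, where $\Pi'=\{m=0\}$. We use the same letter
for the induced rational self-maps of $X$ and $\tX$.
\end{definition}

\begin{remark}\label{rem:voisin}
The graph of $A$ is a plane in the singular cubic $\{f=\det\}\subset\PP(V\oplus J)=\PP^9$, and the graph of $\tA$ is a
$\PP^3$ tangent to this cubic along the plane. So $\Phi$ is induced, on the quotient by $\SL_3$, by the residual plane
construction of \cite{voisin}. The results known for smooth cubics do not apply here and we will not use them. The
computation at a fixed point below is, however, in the spirit of \cite{abr,bai}.
\end{remark}

\begin{proposition}\label{prop:fixed}
If $S$ is general, then $\Phi$ has a fixed point in $X^\circ$ at which its differential is $-2\cdot\operatorname{id}$.
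\end{proposition}
\begin{proof}
We first show that $(\tA,t)\mapsto\det\tA+t^3$ dominates $\Sym^3V^\vee$. Consider
\[\tA=\begin{pmatrix}x_0+x_1&x_0&x_0\\x_0&x_0+x_2&x_0\\x_0&x_0&x_0+x_3\end{pmatrix},\qquad t=x_0+x_1+x_2+x_3,\]
so that $\det\tA$ is the Cayley cubic. The minors of $\tA$ span the six quadrics $x_jx_k$ with $j\neq k$. Varying $\tA$ to
first order therefore produces all cubics vanishing at the four coordinate points, while varying $t$ produces arbitrary
values at these points. So the differential is surjective.

Hence a general $f$ is $\det\tA+t^3$, where $\tA$ has rank at most one at exactly four points $p_0,\ldots,p_3$, which
span $\PP^3$ and do not lie on $\Pi=\{t=0\}$. The point $(\Pi,\tA|_\Pi)$ then lies in $X^\circ$, and is fixed because
$m=t$. Take an arc through it and differentiate \eqref{eq:residual}. We get
\[0=\tr(\adj(\tA)\tA')+t^2(2t'+m').\]
The first term vanishes at each $p_j$, so $m'=-2t'$. As $\pi$ is \'etale at the fixed point, this proves the claim.
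\end{proof}

\begin{corollary}\label{cor:degree}
For every $f\in U$ we have $\Phi^*\omega=-8\omega$, and $\Phi$ is dominant of degree $64$.
\end{corollary}
\begin{proof}
For general $f$, Proposition \ref{prop:fixed} shows that $\Phi$ is dominant. The form $\Phi^*\omega$ is then holomorphic
on $\tX$, so is a constant multiple of $\omega$, and the fixed point shows that the constant is $(-2)^3$. The open sets
$X^\circ$ form a smooth family over $U$, on which $\Phi$ lifts locally to a holomorphic map into $\cR$. So
$\Phi^*\omega+8\omega$ is a holomorphic relative form on this family. It vanishes on the general fibre, hence on all of
them. In particular $\Phi$ is always dominant, and
\[\deg\Phi\int_{\tX}|\omega|^2=\int_{\tX}|\Phi^*\omega|^2=64\int_{\tX}|\omega|^2.\qedhere\]
\end{proof}

To bound the other dynamical degrees we need the linear system defining $\pi\circ\Phi$. By \eqref{eq:residual}, $m$ has
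weight $-2$. Put $B^\sharp=\adj(\rho_A)(q)$, so that $B=B^\sharp/\delta$ on $X^\circ$. From \eqref{eq:m} we see that
\begin{equation}\label{eq:tm}
\tm:=\delta^3m=\delta^3(l+ct)-\delta\tr(A\adj(B^\sharp))-t\det B^\sharp
\end{equation}
is regular on all of $R$, and it has weight $10$. Its four coordinates are thus sections of $10H$ which define
$\pi\circ\Phi$.

\begin{proposition}\label{prop:base}
The coordinates of $\tm$ have no common zero on the smooth locus of $X$. Their pullbacks to $\tX$ vanish to order at
least two along every $E_L$.
\end{proposition}
\begin{proof}
There is no common zero on $X^\circ$ by Lemma \ref{lem:tangent}. Take a smooth point with $\delta=0$, where
$\tm=-t\det B^\sharp$. The net $A$ is not decomposable, so by Lemma \ref{lem:nets}(3) every non-zero element of
$\ker\rho_A$ is invertible. This forces $\dim\ker\rho_A=1$. Consequently $\adj(\rho_A)$ has rank one, with kernel $I_A$
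and image $\ker\rho_A$. Now $I_A$ has a base point, at which $q$ does not vanish, so $q\notin I_A$. Hence $B^\sharp$ is a
non-zero element of $\ker\rho_A$, and $\det B^\sharp\neq0$.

For the second claim, work in a chart $Y$ at a general point of $C_L$. We may assume that the preimage of $C_L$ is the
zero set of the ideal $\mathfrak a=(\alpha_{12},\alpha_{13})$. The two columns of $\rho_A$ which correspond to the entries
$B_{12}$ and $B_{13}$ are multiples of the minors
\[a_{13}a_{23}-a_{12}a_{33},\qquad a_{12}a_{23}-a_{13}a_{22},\]
and so have coefficients in $\mathfrak a$. It follows that $\delta\in\mathfrak a^2$. By Cramer's rule $B^\sharp_{12}$ and
$B^\sharp_{13}$ lie in $\mathfrak a$, and the other four entries of $B^\sharp$ lie in $\mathfrak a^2$. Therefore
$\adj(B^\sharp)$ has entries in $\mathfrak a^2$ and $\det B^\sharp\in\mathfrak a^4$, so \eqref{eq:tm} has coefficients in
$\mathfrak a^4$. An even function on $\CC^2$ which vanishes to order at least four at the origin vanishes to order at
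least two along the exceptional curve over $\CC^2/\pm1$. This gives the claim.
\end{proof}

\begin{theorem}\label{thm:degrees}
We have $\lambda_1(\Phi)\leq10$ and $\lambda_2(\Phi)\leq28$.
\end{theorem}
\begin{proof}
Let $p_1,q_1$ be the projections to $X$ from a resolution of the graph of $\Phi$. As $X$ is $\QQ$-factorial of Picard
number one, $\Phi^*=p_{1*}q_1^*$ and $\Phi_*=q_{1*}p_1^*$ act on numerical classes of divisors by scalars $d_1$ and $d_2$.
Proposition \ref{prop:base} gives $d_1=10$. Since $H^3=3$, we have
\[3d_2=p_1^*H\cdot(q_1^*H)^2.\]
Let $D\subset\tX$ be the preimage of a general plane in $\dP$. It is a smooth surface, on which the $E_L$ cut out $27$
disjoint $(-2)$-curves $\varepsilon_L$ orthogonal to $H$. The number $3d_2$ counts the intersection points, outside the
base locus, of two general members of the linear system that $\tm$ defines on $D$. By Proposition \ref{prop:base} the
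moving part of this system has class $10H-\sum k_L\varepsilon_L$ with all $k_L\geq2$. Hence
\[3d_2\leq\Big(10H-\sum k_L\varepsilon_L\Big)^2=300-2\sum k_L^2\leq300-27\cdot8=84,\]
that is, $d_2\leq28$.

Now fix $k$ and take a general member of the base point free system $|H|$ on $X$. Its pullback under $p_k$ has no
exceptional component, and it meets the open set on which $\Phi,\ldots,\Phi^k$ are all defined and \'etale. Its image under
$(\Phi^k)_*$ is therefore obtained by $k$ times taking the strict transform under $p_1$ and pushing forward by $q_1$. The
strict transform of an effective divisor is at most its total transform, so each step multiplies the degree by at most
$d_2$. Thus $p_k^*H\cdot(q_k^*H)^2\leq3d_2^k$ and $\lambda_2\leq28$. Exchanging the two projections gives
$\lambda_1\leq d_1$.
\end{proof}

\begin{corollary}\label{cor:ergodic}
The probability measure $\mu$ on $\tX$ proportional to $|\omega|^2$ is mixing, and is the unique measure of maximal
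entropy $\log64$. Its Lyapunov exponents are at least $\frac12\log\frac{16}7$, and the repelling periodic points
equidistribute to $\mu$.
\end{corollary}
\begin{proof}
The measure $\mu$ is smooth and $\Phi^*\mu=64\mu$ by Corollary \ref{cor:degree}. Since $\lambda_2\leq28<64$, it is the
measure of Theorem \ref{thm:guedj}.
\end{proof}

This completes the proof of Theorem B.

\section{Periods and the Yukawa Cubic}\label{sec:periods}

We now regard $\omega$ as a section of the Hodge bundle $F^3$ in the variation of Hodge structure $\HH^3(\tX)$ over $U$,
which has Hodge numbers $1,4,4,1$. Write $\nabla$ for the Gauss--Manin connection and $\langle\ ,\ \rangle$ for the cup
product. Recall (see \cite{bg}) that
\[\xi\mapsto\langle\omega,\nabla_\xi^3\omega\rangle\]
depends only on the Kodaira--Spencer class $\kappa(\xi)\in\HH^1(\tX,T_{\tX})$, and is the value there of the \textit{Yukawa
cubic}. Contraction with $\omega$ identifies $\HH^1(\tX,T_{\tX})$ with $\HH^{2,1}$, and takes $\kappa(\xi)$ to
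$\nabla_\xi\omega$ modulo $F^3$.

We will determine the Yukawa cubic from its homogeneity and its growth near the discriminant. For $v\in V$, consider the
polynomial vector field $D_v$ on $\Sym^3V^\vee$ whose value at $f$ is the cubic form
\[D_v(f)=\partial_v\Hess(f),\]
where $\Hess(f)$ is the determinant of the matrix of second derivatives.

\begin{lemma}\label{lem:fields}
The vector fields $D_v$ are tangent to the discriminant. For general $f$, the map $v\mapsto\kappa(D_v)$ is an
isomorphism $V\to\HH^1(\tX,T_{\tX})$.
\end{lemma}
\begin{proof}
At a cubic with a single node $p$, the tangent hyperplane to the discriminant consists of the cubics vanishing at $p$.
Write $f=x_0Q(x_1,x_2,x_3)+C(x_1,x_2,x_3)$ with $p=[1:0:0:0]$. The first row and column of the Hessian matrix vanish at
$p$, and their common entry is identically zero. So $\Hess(f)$ vanishes to order two at $p$, which proves the first
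claim.

The tangent space to the $\GL(V)$-orbit of $f$ is the cubic part of the Jacobian ideal, and $\kappa$ vanishes on it. At the
Fermat cubic, $\Hess(f)$ is a multiple of $x_0x_1x_2x_3$ and the $D_v$ span a complement to this space. The same therefore
holds for general $f$. It remains to see that $\kappa$ has rank four in general. The pair $(\tX,H)$ determines $S$: the
Stein factorisation of the map given by $|H|$ is $\pi$, which is branched along $S^\vee$. As $\tX$ has only countably many
line bundles, the classifying map from a local slice to the orbits into the Kuranishi space of $\tX$ has countable fibres.
So it is generically an immersion.
\end{proof}

\begin{lemma}\label{lem:integrable}
Let $s$ be a local equation of the discriminant at a point of $U^+\setminus U$. For every $\epsilon>0$, the function
$|s|^{-2+\epsilon}$ is locally integrable on $\cR$, and hence on the charts $\cY$.
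\end{lemma}
\begin{proof}
Let $(f,i,A)\in\cR$, where $f$ has a node at $p$. We claim that at this point $s$ either has non-zero differential or has
Hessian of rank at least two. This suffices. In the second case the Morse lemma gives $s=u_1u_2+h$, with $h$ a function of
the remaining coordinates, and the integral of $|u_1u_2+h|^{-2+\epsilon}$ over a bidisc is bounded uniformly in $h$.

Up to a unit, $s$ is the critical value near $p$ of the cubic, written in an affine chart around $p$. So $ds\neq0$ as soon
as some tangent vector to $\cR$ changes the value $f(p)$. If $p\notin\Pi$, we can do this by adding a multiple of $t^3$.
If $p\in\Pi$ and $A(p)$ has rank two, we can do it by varying $A$. The case $A(p)=0$ does not occur, since no plane section
has a triple point at an ordinary node.

Suppose finally that $p\in\Pi$ and $A(p)$ has rank one. Take $p$ to be the origin of the affine chart $z=1$, and consider
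the subfamily of $\cR$ given by
\[\Psi=\det(A+B)+t(q+tl+t^2c+\eta),\qquad B\in J,\ \eta\in\CC.\]
The determinant has Hessian of rank three at a matrix of rank one in $J$. The entries of $A+B$, together with $t$ and
$q+tl+t^2c+\eta$, are part of a coordinate system on the space of all $(x,y,t,B,\eta)$. So $\Psi$ has Hessian of rank five
at the origin. Its Hessian in the variables $x,y,t$ alone is non-degenerate. The Hessian of the critical value, as a
function of $(B,\eta)$, is the Schur complement of this block and so has rank two. This proves the claim.
\end{proof}

\begin{proposition}\label{prop:growth}
Let $\gamma$ be a multivalued flat section of $\HH^3(\tX)$ near a point of $U^+\setminus U$. On every sector of bounded
$\arg s$, the period $\langle\gamma,\omega\rangle$ and its iterated derivatives along the $D_v$ are $O(|s|^{-\epsilon})$ for
every $\epsilon>0$.
\end{proposition}
\begin{proof}
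The map $\cX\to U^+$ is proper and $\omega\wedge d^{20}f$ is holomorphic on the charts. By Lemma \ref{lem:integrable} and
Fubini's theorem,
\[|s|^{-2+\epsilon}\,\|\omega_f\|^2\]
is locally integrable on $U^+$, where $\|\omega_f\|^2=\int_{\tX}|\omega_f|^2$ is the Hodge norm. The Hodge norm of $\gamma$
is bounded on sectors by a power of $-\log|s|$ \cite{schmid}. Hence $|s|^{-2+2\epsilon}|\langle\gamma,\omega\rangle|^2$ is
integrable on sectors.

Complete $s$ to local coordinates $s,w_1,\ldots,w_{19}$. Apply the mean value inequality on a polydisc of radius $|s|/2$
in the first coordinate and of fixed radius in the others. This gives
$\langle\gamma,\omega\rangle=O(|s|^{-\epsilon})$. Cauchy's estimates on the same polydiscs give this bound for all iterated
derivatives along $s\partial_s$ and the $\partial_{w_j}$. By Lemma \ref{lem:fields}, each $D_v$ is a holomorphic
combination of these fields.
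\end{proof}

\begin{theorem}\label{thm:yukawa}
There is a constant $c_0\neq0$ such that for all $f\in U$ and $v\in V$
\[\langle\omega_f,\nabla_{D_v}^3\omega_f\rangle=c_0\,f(v).\]
Consequently, for every $f\in U$ the map $v\mapsto\kappa(D_v)$ is an isomorphism which identifies $S$ with the zero locus
of the Yukawa cubic.
\end{theorem}
\begin{proof}
The left hand side is a cubic form in $v$, so it defines a holomorphic map $U\to\Sym^3V^\vee$. By Proposition
\ref{prop:growth} this map extends to $U^+$, and by Hartogs' theorem to all of $\Sym^3V^\vee$. It is $\SL(V)$-equivariant by
\eqref{eq:weight}. The form $\omega$ has degree $-4$ in $f$. The coefficients of $D_v$ have degree four, so $D_v$ raises
degrees by three. Our map is thus homogeneous of degree $-8+9=1$, hence linear, and by Schur's lemma it is a scalar $c_0$.

Suppose that $c_0=0$. By Lemma \ref{lem:fields} the Yukawa cubic vanishes for general $f$. Its polarisation is the
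derivative $\HH^{2,1}\to\HH^{1,2}$ of the Hodge filtration, so the rank five bundle $F^2$ is flat. Take a basis
$v_1,\ldots,v_4$ of $V$, put $\omega_0=\omega$ and $\omega_j=\nabla_{D_{v_j}}\omega$, and define on $U$ the function
\[W=\left|\det\left(\langle\omega_j,\overline{\omega}_k\rangle\right)_{0\leq j,k\leq4}\right|^{1/2}.\]
The pairing $\langle\ ,\overline{\phantom{x}}\,\rangle$ is flat and is non-degenerate on $F^2$. So $W$ is locally a
constant times the absolute value of a holomorphic function, namely the determinant of the $\omega_j$ in a flat frame of
$F^2$. It is not identically zero by Lemma \ref{lem:fields}, and it is homogeneous of degree $-4-4\cdot1=-8$.

By Proposition \ref{prop:growth}, the plurisubharmonic function $W|\Delta|^{1/8}$ tends to zero along $U^+\setminus U$. It
therefore extends to a plurisubharmonic function on $U^+$, and then across the complement of $U^+$, which has codimension
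at least two. In particular it is bounded above near the origin. But it is non-zero and homogeneous of degree $-8+4=-4$.
This contradiction shows that $c_0\neq0$.

Finally, $S$ is not a cone, so the linear map $v\mapsto\kappa(D_v)$, through which $f$ factors, is injective. It is then
bijective by Proposition \ref{prop:hodge}.
\end{proof}

In particular the Kodaira--Spencer map is everywhere surjective, which gives the first sentence of Theorem C. For the
rest we use the obstruction to domination by products coming from the Mumford--Tate group, an idea of Deligne which was
developed by Schoen \cite{schoen}.

\begin{theorem}\label{thm:notdominated}
If $S$ is very general, then $\HH^3(\tX,\QQ)$ is an irreducible Hodge structure which does not lie in the tensor category
generated by the cohomology of smooth projective curves and surfaces. Hence $X$ is not dominated by a product of curves and
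surfaces, nor by an abelian variety.
\end{theorem}
\begin{proof}
Take $f\in U$ at which the Mumford--Tate group $\mathbf M$ of $\HH^3(\tX,\QQ)$ is the generic one. By \cite{cdk} this
excludes only countably many proper subvarieties. The nearby Hodge filtrations are then conjugate to the given one under
$\mathbf M(\CC)$. So the orbit $O=\mathbf M(\CC)\cdot\omega_f$ contains the germ $\Lambda$ at $\omega_f$ of the cone swept
out by the lines $F^3$. By Theorem \ref{thm:yukawa}, $\Lambda$ is smooth of dimension five, with tangent space $F^2$. A
Hodge substructure whose complexification contains $\omega_f$ is $\mathbf M$-stable, so it contains $F^2$ and its
conjugate, and is everything. This proves irreducibility.

Suppose that $\HH^3(\tX,\QQ)$ lies in the category in question. Then $\mathbf M$ is a quotient of the Mumford--Tate group
of a direct sum of effective Hodge structures $T_j$ of weights at most two. Its Lie algebra $\mathfrak g$ is therefore a
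subquotient of $\bigoplus\operatorname{End}(T_j)$, and has no component of type $(-3,3)$. Hence
\[\mathfrak g_\CC\cdot\omega_f\subset F^1=\omega_f^\perp.\]
Since $\mathbf M$ preserves the cup product up to scalars, the $1$-form $\langle\zeta,d\zeta\rangle$ on $\HH^3(\tX,\CC)$
vanishes on all of $O$. So does its differential, the symplectic form, and thus $\dim O\leq5$. It follows that $\Lambda$ is
open in $O$. The germs of $\Lambda$ at any two of its points are then related by a linear symplectic similitude, so the
Yukawa cubics at these points are projectively equivalent. By Theorem \ref{thm:yukawa}, all cubic surfaces near $S$ would be
isomorphic to $S$, which is absurd.

If a product $Z$ of smooth projective curves and surfaces dominated $X$, then the pullback
$\HH^3(\tX,\QQ)\to\HH^3(Z,\QQ)$ would be non-zero on $\omega$, hence injective. We have just excluded this. Every abelian
variety is dominated by a product of curves, so the last claim follows as well.
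\end{proof}

This completes the proof of Theorem C, and we can return to the Question of the introduction.

\begin{corollary}\label{cor:alldim}
For every $n\geq3$ there is a smooth projective $n$-fold with trivial canonical bundle which has a rational self-map of
large topological degree and is not dominated by an abelian variety.
\end{corollary}
\begin{proof}
Let $S$ be very general. For $n=3$ take $\tX$ and $\Phi$. For $n>3$ take $\tX\times E^{n-3}$, with $E$ an elliptic curve,
and the map $\Phi\times[2]$. Its degree is $64\cdot4^{n-3}$, whereas
\[\lambda_{n-1}=\max\left(\lambda_2(\Phi)\,4^{n-3},\ 64\cdot4^{n-4}\right)\leq28\cdot4^{n-3}.\]
An abelian variety dominating the product would dominate $X$.
\end{proof}

\begin{thebibliography}{ART05}

\bibitem[Ame09]{amerik} E.~Amerik, \textit{A computation of invariants of a rational self-map}, Ann. Fac. Sci. Toulouse
Math. \textbf{18} (2009).

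\bibitem[ABR11]{abr} E.~Amerik, F.~Bogomolov and M.~Rovinsky, \textit{Remarks on endomorphisms and rational points},
Compos. Math. \textbf{147} (2011).

\bibitem[AC08]{ac} E.~Amerik and F.~Campana, \textit{Fibrations m\'eromorphes sur certaines vari\'et\'es \`a fibr\'e
canonique trivial}, Pure Appl. Math. Q. \textbf{4} (2008).

\bibitem[ART05]{art} M.~Artin, F.~Rodriguez-Villegas and J.~Tate, \textit{On the Jacobians of plane cubics}, Adv. Math.
\textbf{198} (2005).

\bibitem[Bai24]{bai} C.~Bai, \textit{On the geometry of the higher dimensional Voisin maps}, preprint (2024).

\bibitem[Bea00]{beauville} A.~Beauville, \textit{Determinantal hypersurfaces}, Michigan Math. J. \textbf{48} (2000).

\bibitem[BD05]{bd} F.~Berteloot and C.~Dupont, \textit{Une caract\'erisation des endomorphismes de Latt\`es par leur
mesure de Green}, Comment. Math. Helv. \textbf{80} (2005).

\bibitem[BG83]{bg} R.~Bryant and P.~Griffiths, \textit{Some observations on the infinitesimal period relations for regular
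threefolds with trivial canonical bundle}, in Arithmetic and Geometry II, Progr. Math. \textbf{36}, Birkh\"auser, 1983.

\bibitem[CD20]{cd} S.~Cantat and C.~Dupont, \textit{Automorphisms of surfaces: Kummer rigidity and measure of maximal
entropy}, J. Eur. Math. Soc. \textbf{22} (2020).

\bibitem[CDK95]{cdk} E.~Cattani, P.~Deligne and A.~Kaplan, \textit{On the locus of Hodge classes}, J. Amer. Math. Soc.
\textbf{8} (1995).

\bibitem[Dan20]{dang} N.-B.~Dang, \textit{Degrees of iterates of rational maps on normal projective varieties}, Proc.
Lond. Math. Soc. \textbf{121} (2020).

\bibitem[DNT15]{dnt} T.-C.~Dinh, V.-A.~Nguy\^en and T.~T.~Truong, \textit{Equidistribution for meromorphic maps with
dominant topological degree}, Indiana Univ. Math. J. \textbf{64} (2015).

\bibitem[DS05]{ds} T.-C.~Dinh and N.~Sibony, \textit{Une borne sup\'erieure pour l'entropie topologique d'une application
rationnelle}, Ann. of Math. \textbf{161} (2005).

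\bibitem[FT21]{ft} S.~Filip and V.~Tosatti, \textit{Kummer rigidity for K3 surface automorphisms via Ricci-flat metrics},
Amer. J. Math. \textbf{143} (2021).

\bibitem[Gue05]{guedj} V.~Guedj, \textit{Ergodic properties of rational mappings with large topological degree}, Ann. of
Math. \textbf{161} (2005).

\bibitem[Kol93]{kollar} J.~Koll\'ar, \textit{Shafarevich maps and plurigenera of algebraic varieties}, Invent. Math.
\textbf{113} (1993).

\bibitem[Men20]{meng} S.~Meng, \textit{Building blocks of amplified endomorphisms of normal projective varieties}, Math.
Z. \textbf{294} (2020).

\bibitem[NZ10]{nz} N.~Nakayama and D.-Q.~Zhang, \textit{Polarized endomorphisms of complex normal varieties}, Math. Ann.
\textbf{346} (2010).

\bibitem[Rep]{report} \textit{Report on the first Jane Street Math+AI Workshop}, arXiv:2612.50916.

\bibitem[Sch73]{schmid} W.~Schmid, \textit{Variation of Hodge structure: the singularities of the period mapping},
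Invent. Math. \textbf{22} (1973).

\bibitem[Sch96]{schoen} C.~Schoen, \textit{Varieties dominated by product varieties}, Internat. J. Math. \textbf{7}
(1996).

\bibitem[Voi04]{voisin} C.~Voisin, \textit{Intrinsic pseudo-volume forms and $K$-correspondences}, in The Fano
Conference, Univ. Torino, 2004.

\bibitem[Zdu90]{zdunik} A.~Zdunik, \textit{Parabolic orbifolds and the dimension of the maximal measure for rational
maps}, Invent. Math. \textbf{99} (1990).

\end{thebibliography}

\end{document}
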